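\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,mathtools,enumerate,esint,geometry,hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^{m-1}}
\newcommand{\uu}{\mathbf u}
\newcommand{\vv}{\mathbf v}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cX}{\mathcal X}
\newcommand{\e}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\de}{\delta}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\D}{\nabla}
\newcommand{\p}{\partial}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\dv}{div}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

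\begin{document}

\title{An Allard-type theorem for free boundary systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the free boundary of vector-valued stationary points of
$$
\int_\Omega\Big(\frac12|\D\uu|^2+W(\uu)\Big),
$$
where $W$ is an arbitrary positive $C^3$ potential, homogeneous of degree $p\in(0,2)$. We impose no symmetry, convexity or nondegeneracy on $W$, and no minimality on $\uu$.

First, we prove that the free boundary is $C^{1,\al}$, for every $\al<1$, wherever $\uu$ is close in $L^2$ to a half-space solution of least energy. For nearly radial potentials this holds for all half-space solutions. Then, we find the least finite value of the Weiss density and show that all points of almost least density are regular. The comparison with scalar equations used for radial potentials is replaced by a calibration, obtained from a Hamilton--Jacobi equation in the target.
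\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and Background}

\subsection{Energy minimizers and stationary solutions}

Let $n,m\ge2$ and $0<p<2$. Throughout, $W:\R^m\to[0,\infty)$ is a potential with
\begin{equation}\label{eq:W}
W\in C^3(\R^m\setminus\{0\}),\qquad W(\xi)>0\ \text{ for }\xi\ne0,\qquad W(t\xi)=t^pW(\xi)\ \text{ for }t\ge0 .
\end{equation}
For an open set $\Omega\subset\R^n$ and $\uu:\Omega\to\R^m$ we consider the energy
$$
E(\uu):=\int_\Omega\cL,\qquad \cL:=\frac12|\D\uu|^2+W(\uu).
$$
Its critical points solve
\begin{equation}\label{eq:system}
\Delta\uu=\D W(\uu)\quad\text{in }\{\uu\neq0\}.
\end{equation}
As $p<2$, they may vanish on open sets, and the main object of interest is the free boundary
$$
\Gamma(\uu):=\Omega\cap\p\{\uu\ne0\}.
$$

The scalar version is the Alt--Phillips problem \cite{Phi83,AltPhi86,DeSSav21}. For systems, the theory has been developed for the radial potential $W=|\xi|^p/p$. The $C^{1,\al}$-regularity of the regular part of $\Gamma(\uu)$ was obtained from an epiperimetric inequality in \cite{ASUW15} for $p=1$ and in \cite{FSW21} for $1<p<2$, and was upgraded to analyticity in \cite{FotKoc24}. See also \cite{DJS23,DuZho24,DTW24} for variants, and \cite{DTW26} for the $W^{2,\infty}$ estimate when $p=1$. The range $0<p<1$ was reached by De Silva, Jeon and Shahgholian \cite{DJS25}, whose paper is our starting point. They prove that flat free boundaries of minimizers are analytic. As in \cite{DeSTor20}, their key observation is that $|\uu|$ is a subsolution, and the components of $\uu$ are supersolutions, of one and the same scalar equation.

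This reduction depends on the rotational symmetry of $W$. Non-radial potentials arise naturally, for instance as the leading term at a subquadratic well of an Allen--Cahn system. In that setting the existence of free boundaries and some measure estimates are known \cite{AGaZ21,AGeZ21}, but not their regularity. In the membrane model of \cite{Ma26}, regularity is proved at points where the problem reduces to a scalar one.

Our aim is to show that the regularity theory needs neither symmetry nor minimality. We work in the following class.

\begin{defn}\label{def:stat}
A locally Lipschitz map $\uu:\Omega\to\R^m$ is a \emph{stationary solution} if it satisfies \eqref{eq:system} and
\begin{equation}\label{eq:inner}
\int_\Omega T_{ij}\,\p_iX_j=0\quad\text{for all }X\in C_c^\infty(\Omega;\R^n),\qquad T_{ij}:=\p_i\uu\cdot\p_j\uu-\cL\,\de_{ij}.
\end{equation}
\end{defn}

None of our constants depends on the Lipschitz norm. Local minimizers are stationary solutions. Indeed, their Lipschitz continuity follows from linear theory if $p\ge1$. If $p<1$ it follows from the proof of \cite[Theorem 1.1]{DJS25}, which rests on the inequality $W(\xi)-W(\xi')\le C|\xi-\xi'|^p$.

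\subsection{Notation}
We write $x=(x',x_n)$, and denote by $B_r(x)$ and $B_r'$ balls in $\R^n$ and $\R^{n-1}$. Repeated indices are summed. Points of the target $\R^m$ are called $\xi$. We set
$$
\ka:=\frac2{2-p}>1,\qquad s:=\ka p=2\ka-2,\qquad \la:=1+\frac p2 .
$$
The rescalings $\uu_{x_0,r}(x):=r^{-\ka}\uu(x_0+rx)$ preserve stationary solutions. For $f\in\Sp$ we put
$$
U_f(t):=c_f\,(t^+)^\ka f,\qquad c_f:=\Big(\frac{pW(f)}{\ka(\ka-1)}\Big)^{\frac1{2-p}} .
$$
If $f$ is a critical point of $W|_{\Sp}$ and $|e|=1$, then $U_f(x\cdot e)$ is a stationary solution, called a \emph{half-space solution}. Those of least energy correspond to
$$
\cM:=\{f\in\Sp:\ W(f)=\min\nolimits_{\Sp}W\}.
$$
Constants depending only on $n,m,W$ and the H\"older exponent $\al$ are called universal.

\subsection{Main results}
Our first result says that flatness implies regularity for every potential.

\begin{thm}\label{thm:flat}
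Let $W$ satisfy \eqref{eq:W} and let $0<\al<1$. There is a universal $\bar\e>0$ with the following property. If $\uu$ is a stationary solution in $B_1$ and
\begin{equation}\label{eq:flat}
\|\uu-U_f(x_n)\|_{L^2(B_1)}\le\bar\e
\end{equation}
for some $f\in\cM$, then there is a function $\varrho$ with $\|\varrho\|_{C^{1,\al}(B_{1/2}')}\le1$ such that
$$
\{\uu\neq0\}=\{x_n>\varrho(x')\}\quad\text{in }B'_{1/2}\times(-\tfrac12,\tfrac12).
$$
\end{thm}

The closed set $\cM$ is arbitrary, and the minimum of $W|_{\Sp}$ may be degenerate to any order. Near the radial potential we can also treat saddle points and maxima.

\begin{thm}\label{thm:near}
There is $\de=\de(m,p,\al)>0$ such that, if $W$ satisfies \eqref{eq:W} and $\|W-1/p\|_{C^2(\Sp)}\le\de$, then Theorem \ref{thm:flat} holds for every critical point $f$ of $W|_{\Sp}$.
\end{thm}

Next, we replace flatness by a condition on a single number. The Weiss density of $\uu$ at $x_0\in\Gamma(\uu)$ is the monotone limit
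$$
\Theta(x_0):=\lim_{r\to0}\ \frac1{r^{n+s}}\Big(\int_{B_r(x_0)}\cL-\frac\ka{2r}\int_{\p B_r(x_0)}|\uu|^2\Big)\in[-\infty,\infty).
$$
The value $-\infty$ occurs only where $\uu$ vanishes more slowly than $|x-x_0|^\ka$, for example at a zero with nonzero gradient. Let $\Theta_0$ be the density of $U_f(x_n)$ at the origin, for $f\in\cM$. The following is the analogue of Allard's theorem \cite{All72}.

\begin{thm}\label{thm:allard}
Let $W$ satisfy \eqref{eq:W} and let $0<\al<1$. There is a universal $\e_*>0$ such that the following holds. If $\uu$ is a stationary solution and $x_0\in\Gamma(\uu)$ has $\Theta(x_0)>-\infty$, then
$$
\Theta(x_0)\ge\Theta_0 .
$$
If moreover $\Theta(x_0)<\Theta_0+\e_*$, then near $x_0$ the free boundary is a $C^{1,\al}$ hypersurface, and $\uu$ vanishes identically on exactly one side of it.
\end{thm}

Even for $W=|\xi|^p/p$ with $p<1$ this adds to \cite{DJS25}. There the lower bound is used only for homogeneous solutions whose zero set has interior points, following \cite{FSW21}. By the proof of Theorem \ref{thm:allard} and Lemma \ref{lem:comp}, the flatness hypothesis of \cite[Theorem 1.3]{DJS25} holds at a small scale around any point with $-\infty<\Theta<\Theta_0+\e_*$, if $\e_*$ is small. Hence the free boundary of a minimizer is analytic near such a point.

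\begin{rem}
We do not prove regularity beyond $C^{1,\al}$ for general $W$, and we do not study points of higher density, such as two-phase points. One should not expect flatness to suffice for all directions $f$. Take $W=(|\xi^1|^p+|\xi^2|^p)/p$, which is smooth except on the axes, and let $u_0$ be the scalar half-space solution. Then $(u_0(x_n),u_0(x\cdot e))$ is a minimizer whose free boundary has a corner for $e\ne e_n$ near $e_n$. As $e\to e_n$, it converges to the half-space solution with $f=(1,1)/\sqrt2$, a maximum point of $W|_{\mathbb S^1}$.
\end{rem}

\subsection{Calibrations}
Besides the half-space solutions, \eqref{eq:system} has one-dimensional solutions which leave the origin along curved paths. When the minimum is degenerate, their blow-ups may converge very slowly. We therefore measure flatness by a quantity that vanishes on all of them.

\begin{defn}\label{def:cal}
Let $\beta,\si>0$. Let $\phi\in C^2(\R^m\setminus\{0\})$ and $\tau\in C^1(\R^m\setminus\{0\})$ be positive and homogeneous of degrees $\la$ and $1/\ka$. Set
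$$
P:=W-\tfrac12|\D\phi|^2,\qquad Y:=\tau\D\phi,\qquad h:=\phi/|\xi|^\la .
$$
We call $(\phi,\tau)$ a \emph{$(\beta,\si)$-calibration} if in $\R^m\setminus\{0\}$
\begin{enumerate}[(C1)]
\item $\D\phi\cdot\D\tau=1$;
\item $P\ge0$ and $Y\cdot\D P\ge0$;
\item $z\cdot DY z\ge\beta|z|^2$ for all $z\in\R^m$;
\item $P=0$ in $\{h<\si\}$.
\end{enumerate}
A direction $f\in\Sp$ is \emph{admissible} if $h(f)<\si$ and $\D h(f)=0$.
\end{defn}

We extend $\phi,\D\phi,\tau,Y,P$ by zero at the origin. For a radial potential, $\phi$ and $\tau$ are powers of $|\xi|$, $P=0$ and $Y=\ka\xi$.

\begin{prop}\label{prop:cal}
Let $0<\beta<\ka$. Every $W$ as in \eqref{eq:W} has, for some $\si$, a $(\beta,\si)$-calibration for which all $f\in\cM$ are admissible. If $\|W-1/p\|_{C^2(\Sp)}\le\de(m,p,\beta)$, it has one for which all critical points of $W|_{\Sp}$ are admissible.
\end{prop}

Given a calibration and a unit vector $\nu\in\R^n$, we define the \emph{excess}
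\begin{equation}\label{eq:excess}
\cE(\uu,x_0,r,\nu):=\frac1{r^{n+s}}\int_{B_r(x_0)}\Big(\frac12\big|\D\uu-\D\phi(\uu)\otimes\nu\big|^2+P(\uu)\Big).
\end{equation}
The integrand equals $\cL-\p_\nu(\phi(\uu))$. We prove that $\cE$ decays like a power of $r$. The main difficulty is to prevent it from concentrating on the free boundary, with no competitors or barriers at hand. For this we combine the outer variation along $Y$ with an inner variation. The terms of first order cancel, and what remains is coercive thanks to (C3).

Bounding the energy from below by means of a function like $\phi$ is classical in phase transitions, see e.g.\ \cite{Bal90}. The excess decay scheme is that of De Giorgi and Allard, and it was carried over to diffuse interfaces in \cite{Wan17,DHP24}. Non-minimizing solutions of the Bernoulli problem are studied in \cite{KriWei25}. In Section \ref{sec:density} we use translations as directions of instability, an idea which we take from Colding and Minicozzi \cite{ColMin12}.

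\subsection{Structure of the paper}
Section \ref{sec:basic} collects estimates for stationary solutions, and Section \ref{sec:cal} proves Proposition \ref{prop:cal}. Section \ref{sec:cacc} contains a Caccioppoli type inequality and the analysis of the linearized problem. In Section \ref{sec:flat} we prove the decay of the excess and deduce Theorems \ref{thm:flat} and \ref{thm:near}. Theorem \ref{thm:allard} is proved in Section \ref{sec:density}.

\section{Basic estimates for stationary solutions}\label{sec:basic}

Let $\uu$ be a stationary solution. It is of class $C^3$ in $\{\uu\ne0\}$. Let $Y\in C^1(\R^m\setminus\{0\};\R^m)$ be homogeneous of degree one and let $\psi\in C_c^\infty(\Omega)$. We test \eqref{eq:system} with $\psi\,\chi(|\uu|/\e)Y(\uu)$, where $\chi$ is smooth, $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. The term containing $\chi'$ is bounded by $C\int_{\{\e<|\uu|<2\e\}\cap\operatorname{supp}\psi}|\D\uu|^2$, which tends to zero. Therefore
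\begin{equation}\label{eq:outer}
\int\psi\,\big(\p_j\uu\cdot DY(\uu)\p_j\uu+(Y\cdot\D W)(\uu)\big)+Y(\uu)\cdot\p_j\uu\ \p_j\psi=0 ,
\end{equation}
where the integrand is understood to be zero on $\{\uu=0\}$. The choice $Y(\xi)=\xi$ gives
\begin{equation}\label{eq:sub}
\tfrac12\Delta|\uu|^2=|\D\uu|^2+pW(\uu)\quad\text{in the sense of distributions.}
\end{equation}
In particular $|\uu|^2$ is subharmonic, and
\begin{equation}\label{eq:bounds}
\sup_{B_{r/2}(x_0)}|\uu|^2+r^2\fint_{B_{r/2}(x_0)}\cL\le C\fint_{B_r(x_0)}|\uu|^2 .
\end{equation}

\begin{lem}[Nondegeneracy]\label{lem:nondeg}
If $x_0\in\overline{\{\uu\ne0\}}$ and $B_r(x_0)\Subset\Omega$, then $\sup_{B_r(x_0)}|\uu|\ge cr^\ka$.
\end{lem}

\begin{proof}
By continuity we may assume $\uu(x_0)\neq0$. In $\{\uu\neq0\}$ we have $\Delta|\uu|\ge pW(\uu)/|\uu|\ge c|\uu|^{p-1}$. So $z:=|\uu|^{2-p}$ satisfies $\Delta z\ge c-C|\D z|^2/z$. The function $z-c_1|x-x_0|^2$ has a positive maximum on $\overline{B_r(x_0)}$. At an interior maximum point we would have $|\D z|^2\le4c_1z$ and $\Delta z\le2nc_1$, which is impossible for small $c_1$. Hence $z\ge c_1r^2$ somewhere on $\p B_r(x_0)$.
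\end{proof}

We shall need the monotonicity formula of Weiss \cite{Wei98} for all exponents up to $\ka$. Set
$$
\Phi_\gamma(x_0,r):=r^{2-n-2\gamma}\Big(\int_{B_r(x_0)}\cL-\frac\gamma{2r}\int_{\p B_r(x_0)}|\uu|^2\Big),
$$
and let $\uu_\rho$ denote the radial derivative with respect to $x_0$.

\begin{prop}\label{prop:Weiss}
Let $\uu\in W^{1,2}_{\loc}$ satisfy \eqref{eq:inner} and \eqref{eq:sub}. Then $\Phi_\gamma(x_0,\cdot)$ is nondecreasing for $0<\gamma\le\ka$, and
\begin{equation}\label{eq:Weiss}
\frac{d}{dr}\Phi_\ka(x_0,r)=r^{-n-s}\int_{\p B_r(x_0)}\Big|\uu_\rho-\frac\ka r\uu\Big|^2 .
\end{equation}
\end{prop}

\begin{proof}
Let $x_0=0$. Radial test functions in \eqref{eq:sub} and \eqref{eq:inner} give, for a.e.\ $r$,
\begin{equation}\label{eq:Poh}
\int_{B_r}\big(|\D\uu|^2+pW\big)=\int_{\p B_r}\uu\cdot\uu_\rho,\qquad
\int_{B_r}\big((n-2)\cL+2W\big)=r\int_{\p B_r}\big(\cL-|\uu_\rho|^2\big).
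\end{equation}
Differentiating $\Phi_\gamma$ and inserting these identities, we find
$$
r^{n-1+2\gamma}\Phi_\gamma'=r\int_{\p B_r}\Big|\uu_\rho-\frac\gamma r\uu\Big|^2+2\Big(1-\frac\gamma\ka\Big)\int_{B_r}W .\qedhere
$$
\end{proof}

By \eqref{eq:bounds}, a sequence of stationary solutions which is bounded in $L^2_{\loc}$ is bounded in $L^\infty_{\loc}\cap W^{1,2}_{\loc}$. The next lemma improves the convergence.

\begin{lem}\label{lem:comp}
Let $\uu_k$ be stationary solutions with $\uu_k\to\vv$ in $L^2_{\loc}(\Omega)$, and let $D\subset\Omega$ be open.
\begin{enumerate}[(a)]
\item If $\vv=0$ in $D$, then on each compact subset of $D$ we have $\uu_k=0$ for large $k$.
\item If $\vv$ is $C^2$ and has no zeros in $D$, then $\uu_k\to\vv$ locally uniformly in $D$.
\item Suppose $\vv=U(x_n)$, where $U$ is continuous, vanishes for $t\le0$, and is $C^2$ without zeros for $t>0$. Then $\uu_k\to\vv$ locally uniformly in $\Omega$.
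\end{enumerate}
\end{lem}

\begin{proof}
Part (a) follows from \eqref{eq:bounds} and Lemma \ref{lem:nondeg}. Part (c) follows from (a), (b), and \eqref{eq:bounds} in small balls centered on $\{x_n=0\}$.

To prove (b), fix $x_0\in D$ and a small universal $\gamma\in(0,1)$ to be chosen. Let $\eta$ be a cutoff between $B_{2r}(x_0)$ and $B_{3r}(x_0)$. By \eqref{eq:sub},
$$
\limsup_k\int_{B_{2r}(x_0)}\cL(\uu_k)\le C\int\eta\,\Delta|\vv|^2\le C(\vv)r^n .
$$
On the other hand, by subharmonicity, for $x\in B_r(x_0)$, $r$ small and $k$ large,
$$
\frac1r\int_{\p B_r(x)}|\uu_k|^2\ge\frac n{r^2}\int_{B_r(x)}|\uu_k|^2\ge c(\vv)r^{n-2}.
$$
Thus we can fix $r$ so that, for large $k$, the solution $\uu=\uu_k$ satisfies
\begin{equation}\label{eq:neg}
\Phi_\gamma(x,t)\le\Phi_\gamma(x,r)<0\qquad\text{for }x\in B_r(x_0),\ 0<t\le r .
\end{equation}
At a zero $x$ of a Lipschitz map, $\Phi_\gamma(x,0+)=0$. Hence $\uu$ has no zeros in $B_r(x_0)$.

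We now use a standard point selection. Let $M:=|\D\uu|/|\uu|$, and let $\bar x$ maximize $(\frac34r-|x-x_0|)M(x)$ on $\overline{B_{3r/4}(x_0)}$. Suppose that the maximum exceeds $2$, and put $t:=1/M(\bar x)$. Then $M\le2/t$ in $B_t(\bar x)$, so $|\uu|$ is comparable to $|\uu(\bar x)|$ there. By \eqref{eq:neg} we get $\fint_{B_t(\bar x)}\cL\le C\gamma|\uu(\bar x)|^2t^{-2}$. It follows that
$$
|\Delta\uu|\le\frac C{|\uu(\bar x)|}\fint_{B_t(\bar x)}W(\uu)\le C\gamma|\uu(\bar x)|t^{-2}\quad\text{in }B_t(\bar x).
$$
The interior gradient estimate gives $M(\bar x)\le C\sqrt\gamma/t$, which is a contradiction for small $\gamma$. Therefore $|\D\uu_k|\le8|\uu_k|/r$ in $B_{r/2}(x_0)$, and (b) follows.
\end{proof}

\section{Construction of calibrations\\ (Proof of Proposition \ref{prop:cal})}\label{sec:cal}

In this section $\D_S$, $\D_S^2$ and $\Delta_S$ act on $\Sp$. The point of the next lemma is that only a one-sided smallness of the Hessian is required.

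\begin{lem}\label{lem:HJ}
There are $\de_0,C>0$, depending only on $m$ and $p$, such that the following holds. Let $\de\le\de_0$ and let $\tilde g\in C^3(\Sp)$ satisfy $\|\tilde g-\la^2/2\|_{C^1}\le\de$ and $\D_S^2\tilde g\ge-\de I$. Then there are $h\in C^{2,1}(\Sp)$ and $q\in C^{1,1}(\Sp)$ with
\begin{gather}
\la^2h^2+|\D_Sh|^2=2\tilde g,\qquad \frac\la\ka hq+\D_Sh\cdot\D_Sq=1,\label{eq:HJ}\\
\|h-1\|_{C^1}+\|q-\ka/\la\|_{C^1}\le C\de,\qquad \D^2_Sh\ge-C\de I.\label{eq:HJest}
\end{gather}
\end{lem}

\begin{proof}
We use vanishing viscosity. After averaging over small rotations we may assume that $\tilde g$ is smooth, as our bounds involve only its $C^3$ norm. For $\e>0$ and $t\in[0,1]$ consider
\begin{equation}\label{eq:visc}
-\e\Delta_Sh+\tfrac12|\D_Sh|^2+\tfrac12\la^2h^2=g_t:=(1-t)\tfrac12\la^2+t\tilde g,\qquad h>0 .
\end{equation}
The linearized operator $L:=-\e\Delta_S+\D_Sh\cdot\D_S+\la^2h$ is invertible, and $|h-1|\le C\de$ by the maximum principle.

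Let $K_a$ be the rotation fields $\xi^i\p_j-\xi^j\p_i$, $i<j$. They commute with $\Delta_S$, their commutators are linear combinations of the $K_a$, and
$$
\D_Sv\cdot\D_Sw=K_av\,K_aw,\qquad K_a(\D_Sv\cdot\D_Sw)=\D_SK_av\cdot\D_Sw+\D_Sv\cdot\D_SK_aw .
$$
We write $h_a=K_ah$, $h_{ab}=K_aK_bh$, and so on. From $Lh_a=K_ag_t$ we obtain $|\D_Sh|\le C\de$. By the method of continuity, \eqref{eq:visc} has a continuous family of smooth solutions, starting from $h=1$ at $t=0$. Below, $O(1)$ denotes quantities bounded in terms of $m$, $p$ and $\|\tilde g\|_{C^3}$.

\medskip\noindent\emph{Step 1 (Second derivatives).} For a unit vector $z=(z_a)$ let $K=z_aK_a$. Then
\begin{equation}\label{eq:K2}
L(K^2h)=K^2g_t-\la^2(Kh)^2-|\D_SKh|^2 ,
\end{equation}
so $K^2h\le O(1)$. Let $-\mu$ be the minimum of $K^2h=z_az_bh_{ab}$ over $z$ and over $\Sp$. Then $\mu\ge0$, since $K^2h$ has mean zero. At a minimum point, $z$ is an eigenvector of the symmetric part of $(h_{ab})$ with eigenvalue $-\mu$. The antisymmetric part is bounded by $C|\D_Sh|$. Hence $|\D_SKh|^2\le2\mu^2+C\de^2$ there. Since $K^2g_t\ge-C\de$, \eqref{eq:K2} gives
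$$
\la^2h\,\mu\le C\de+2\mu^2 .
$$
Now $\mu$ is continuous in $t$ and vanishes at $t=0$, so $\mu\le C\de$ for all $t$ if $\de_0$ is small. In particular $\D_S^2h\ge-C\de I$ and $h_{ab}=O(1)$. From now on $t=1$.

\medskip\noindent\emph{Step 2 (Third derivatives).} Differentiating \eqref{eq:visc} three times and commuting the fields, we get
$$
Lh_{abc}+h_{da}h_{dbc}+h_{db}h_{adc}+h_{dc}h_{abd}=O(1).
$$
We multiply by $h_{abc}$, sum, and evaluate at a maximum point of $\Sigma:=\sum h_{abc}^2$. This gives $(\la^2h-3\mu)\Sigma\le O(1)\sqrt\Sigma$. Thus $\|h\|_{C^3}=O(1)$.

\medskip\noindent\emph{Step 3 (The function $q$).} Let $L':=-\e\Delta_S+\D_Sh\cdot\D_S+\frac\la\ka h$, and let $q$ solve $L'q=1$. Then $|q-\ka/\la|\le C\de$. The argument of Step 2, applied first to
$$
L'q_a+h_{da}q_d=-\tfrac\la\ka h_aq\qquad\text{and then to}\qquad L'q_{ab}+h_{da}q_{db}+h_{db}q_{ad}=O(1),
$$
gives $|\D_Sq|\le C\de$ and $\|q\|_{C^2}=O(1)$. We conclude by letting $\e\to0$ along a subsequence.
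\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cal}]
Multiplying $W$ by $c^2$, $\phi$ by $c$ and $\tau$ by $1/c$ preserves (C1)--(C4), with $c\si$ in place of $\si$. So we may assume that $g:=W|_{\Sp}$ has minimum $g_0=\la^2/2$.

Given $\tilde g$ as in Lemma \ref{lem:HJ}, extend $h,q,g,\tilde g$ by homogeneity of degree zero and set
$$
\phi:=|\xi|^\la h,\qquad \tau:=|\xi|^{1/\ka}q .
$$
By \eqref{eq:HJ}, (C1) holds and $P=|\xi|^p(g-\tilde g)$. Moreover $Y=\la qh\,\xi+|\xi|\,q\D_Sh$. By \eqref{eq:HJest},
$$
DY=\la qh\,I+q\D^2_Sh+O(\de)\ge(\ka-C\de)I
$$
as quadratic forms. Thus (C3) holds for small $\de$. Differentiating the first equation in \eqref{eq:HJ}, we find
\begin{equation}\label{eq:gradh}
(\la^2hI+\D^2_Sh)\D_Sh=\D_S\tilde g,\qquad\text{with }\la^2hI+\D_S^2h\text{ positive definite.}
\end{equation}

If $g$ is $C^2$-close to a constant, we take $\tilde g=g$ and $\si>\max h$. Then $P\equiv0$, and all critical points of $g$ are admissible by \eqref{eq:gradh}.

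In general we truncate $g$. Let $\de_1>0$. As $\int_0^1dt/t=\infty$, there is a smooth function $\chi$ on $[0,\infty)$ with
$$
\chi(t)=t\ \text{ near }0,\qquad 0\le\chi'\le1,\qquad -\de_1\le t\chi''(t)\le0,\qquad \chi'=0\ \text{ on }[\de_1,\infty).
$$
Set $\tilde g:=g_0+\chi(g-g_0)\le g$. We have $|\D_Sg|^2\le C(g-g_0)$, and $\D_S^2g\ge0$ on $\cM$. Also, $\{g\le g_0+\de_1\}$ shrinks to $\cM$ as $\de_1\to0$. Since
$$
\D_S\tilde g=\chi'\D_Sg,\qquad \D_S^2\tilde g=\chi'\D_S^2g+\chi''\,\D_Sg\otimes\D_Sg,
$$
the hypotheses of Lemma \ref{lem:HJ} hold for any given $\de$, once $\de_1$ is small.

We check (C2). By \eqref{eq:gradh}, $\D_Sh=0$ where $\chi'=0$, and $\D_Sh\cdot\D_Sg\ge0$ where $\chi'>0$. Hence
$$
Y\cdot\D P=|\xi|^p\,q\,\big(\la ph(g-\tilde g)+(1-\chi')\D_Sh\cdot\D_Sg\big)\ge0 .
$$

Finally, at a minimum point of $h$ we have $\la^2h^2=2\tilde g\ge\la^2$, so $h\ge1$. By \eqref{eq:HJ}, $h=1$ exactly on $\{\tilde g=g_0\}=\cM$. As $\tilde g=g$ near $\cM$, (C4) holds for some $\si>1$, and all $f\in\cM$ are admissible.
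\end{proof}

\section{A Caccioppoli type inequality and the linearized problem}\label{sec:cacc}

In this section and the next we fix $\al\in(0,1)$ and a $(\beta,\si)$-calibration with
$$
\max\{\tfrac12,\ \ka-1+\al\}<\beta<\ka,\qquad\text{and we put}\quad \al_0:=\beta-\ka+1\in(\al,1).
$$
By homogeneity $|\D\phi|\simeq|\xi|^{p/2}$. A \emph{profile} is a solution $U\in C^1(\R;\R^m)$ of
$$
U'=\D\phi(U),\qquad U=0\ \text{ on }(-\infty,0],\qquad U\neq0\ \text{ on }(0,\infty).
$$
By (C1), $\tau(U(t))=t^+$. Consequently $|U|\simeq t^\ka$ and $|U'|\simeq t^{\ka-1}$ for $t>0$. Since
\begin{equation}\label{eq:hmon}
\D h\cdot\D\phi=|\xi|^\la|\D h|^2\ge0,
\end{equation}
$h$ is nondecreasing along profiles. If $f$ is admissible, then the ray through $f$ is invariant under the flow of $\D\phi$, and $\D W=D^2\phi\,\D\phi$ on it. Hence $U_f$ is a profile.

\begin{lem}\label{lem:profile}
Let $\uu_k$ be uniformly bounded stationary solutions in $B_1$, with $0\in\Gamma(\uu_k)$ and $\cE(\uu_k,0,1,e_n)\to0$. Then a subsequence converges locally uniformly to $U(x_n)$, where $U$ is a profile. On each compact subset of $B_1\cap\{x_n<0\}$ it vanishes for large $k$.
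\end{lem}

\begin{proof}
A subsequence converges in $L^2_{\loc}$, and weakly in $W^{1,2}_{\loc}$, to a map $\vv$ with $\D\vv=\D\phi(\vv)\otimes e_n$. So $\vv=U(x_n)$ with $U'=\D\phi(U)$. In particular $\phi(U)$ is nondecreasing, and $U$ is $C^2$ where it is not zero. By Lemma \ref{lem:nondeg} and \eqref{eq:bounds}, $U$ does not vanish identically in any neighborhood of $0$. Hence $U\ne0$ for $t>0$. Since $\uu_k(0)=0$, Lemma \ref{lem:comp}(b) forces $U(0)=0$. Thus $U$ extends to a profile, and we apply Lemma \ref{lem:comp}(a) and (c).
\end{proof}

For a stationary solution $\uu$ we write
$$
N:=\D\phi(\uu),\qquad Z_j:=\p_j\uu-\de_{jn}N,\qquad Z=(Z',Z_n),\qquad \cX:=\tfrac12|Z|^2+P(\uu).
$$
All of these vanish a.e.\ on $\{\uu=0\}$. Expanding the definition of $T$ gives
\begin{equation}\label{eq:T}
T_{jn}=N\cdot Z_j+R_j,\qquad R_j=Z_j\cdot Z_n\ \ (j<n),\qquad R_n=\tfrac12|Z_n|^2-\tfrac12|Z'|^2-P(\uu),
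\end{equation}
so that $|R|\le C\cX$.

\begin{lem}[Caccioppoli type inequality]\label{lem:cacc}
Let $c\in\R$ and $y:=\tau(\uu)-x_n-c$. For every nonnegative $\psi\in C_c^\infty(\Omega)$,
\begin{equation}\label{eq:cacc}
\int\psi\,\cX\le C\int|\D\psi|\,\big(|y|\,|N|\,|Z|+|x_n+c|\,\cX\big).
\end{equation}
\end{lem}

\begin{proof}
In $\{\uu\ne0\}$ let $A:=D^2\phi(\uu)$ and $\ell:=\D\tau(\uu)$. Then
$$
DYz=(\ell\cdot z)N+\tau Az,\qquad \ell\cdot N=1,\qquad \D W=AN+\D P .
$$
Substituting $\p_n\uu=N+Z_n$, we obtain
\begin{align*}
\p_j\uu\cdot DY\p_j\uu+Y\cdot\D W
&=Z_j\cdot DYZ_j+N\cdot Z_n+Y\cdot\D P+|N|^2\,\ell\cdot\p_n\uu+2\tau AN\cdot\p_n\uu\\
&=Z_j\cdot DYZ_j+N\cdot Z_n+Y\cdot\D P+\p_n\big(\tau|N|^2\big).
\end{align*}
The function $\tau|\D\phi|^2$ is homogeneous of degree $\la>1$, hence $C^1$ on $\R^m$. So we may integrate the last term by parts, and \eqref{eq:outer} becomes
$$
\int\psi\,\big(Z_j\cdot DYZ_j+N\cdot Z_n+Y\cdot\D P\big)+\tau\,N\cdot Z_j\ \p_j\psi=0 .
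$$
On the other hand, \eqref{eq:inner} with $X=(x_n+c)\psi e_n$ reads
$$
\int\psi\,(N\cdot Z_n+R_n)+(x_n+c)(N\cdot Z_j+R_j)\,\p_j\psi=0 .
$$
When we subtract, the terms $\psi N\cdot Z_n$ cancel:
$$
\int\psi\,\big(Z_j\cdot DYZ_j+Y\cdot\D P-R_n\big)=\int\big((x_n+c)R_j-y\,N\cdot Z_j\big)\,\p_j\psi .
$$
By (C2), (C3) and \eqref{eq:T}, the bracket on the left is at least $(\beta-\frac12)|Z|^2+P$.
\end{proof}

Suppose that $P\equiv0$ near the values taken by $\uu$ in an open subset of $\{\uu\ne0\}$. Then $\Delta\uu=AN$ there, and $\zeta=Z$ solves
\begin{equation}\label{eq:lin}
\p_j\zeta_j+A\zeta_n=0,\qquad \p_n\zeta_i-A\zeta_i=\p_i\zeta_n,\qquad \p_i\zeta_l=\p_l\zeta_i\qquad(i,l<n),
\end{equation}
with $A=D^2\phi(\uu)$. The linearized problem is the same system with $\uu$ replaced by a profile.

\begin{prop}\label{prop:lin}
Let $U$ be a profile, $A=A(x_n):=D^2\phi(U(x_n))$, and $Q:=B'_{1/2}\times(0,\frac12)$. Let $\zeta\in W^{1,2}_{\loc}(Q)$ solve \eqref{eq:lin}, with $\|\zeta\|_{L^2(Q)}\le2$ and
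\begin{equation}\label{eq:Neu}
\int_QU'(x_n)\cdot\zeta_j\ \p_j\psi=0\qquad\text{for all }\psi\in C_c^\infty\big(B'_{1/2}\times(-\tfrac12,\tfrac12)\big).
\end{equation}
Then there is $b\in\R^{n-1}\times\{0\}$ with $|b|\le C_*$ such that
\begin{equation}\label{eq:lindecay}
|\zeta-U'(x_n)\otimes b|\le C_*\,x_n^{\ka-1}|x|^{\al_0}\quad\text{in }B'_{1/4}\times(0,\tfrac14).
\end{equation}
The constant $C_*$ is universal. In particular it does not depend on $U$.
\end{prop}

\begin{proof}
The hypotheses are preserved by mollification in $x'$, up to slightly shrinking $Q$. So we may assume that $\zeta$ is smooth in $x'$, with all tangential derivatives in $L^2$. These derivatives also satisfy \eqref{eq:lin} and \eqref{eq:Neu}.

\medskip\noindent\emph{Step 1 (The linearized flow).} For $0<t\le r$, let $\Pi(t,r)$ be the matrix solving $\p_t\Pi=A(t)\Pi$ with $\Pi(r,r)=I$. It is the differential of the flow of $\D\phi$. Let $\ell(t):=\D\tau(U(t))$, so that $|\ell(t)|\le Ct^{1-\ka}$. Along the flow $\tau$ increases at unit rate. Hence
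$$
\ell(t)\cdot\Pi(t,r)z=\ell(r)\cdot z,\qquad \Pi(t,r)U'(r)=U'(t),\qquad \ell\cdot U'=1 .
$$
If $z\perp\ell(r)$, then $z(t):=\Pi(t,r)z$ stays orthogonal to $\ell(t)$. By (C3),
$$
\tfrac12\,\p_t|z(t)|^2=z(t)\cdot Az(t)=\frac{z(t)\cdot DYz(t)}t\ge\frac\beta t|z(t)|^2,
$$
so $|z(t)|\le(t/r)^\beta|z|$. Splitting a general $z$ along $U'(r)$ and $\ell(r)^\perp$, we get
\begin{equation}\label{eq:Pi}
\big|\Pi(t,r)z-(\ell(r)\cdot z)\,U'(t)\big|\le C\Big(\frac tr\Big)^\beta|z|,\qquad |\Pi(t,r)|\le C\Big(\frac tr\Big)^{\ka-1}.
\end{equation}

\medskip\noindent\emph{Step 2 (Estimates on vertical lines).} Fix $x'$, write $t=x_n$, and let $t_0:=3/8$. By \eqref{eq:lin} and the symmetry of $A$,
$$
\p_t\big(\Pi(t,r)z\cdot\zeta_n(t)\big)=-\sum_{i<n}\Pi(t,r)z\cdot\p_i\zeta_i(t).
$$
So $\Pi(t,r)z\cdot\zeta_n(t)$ has a limit as $t\to0$. If $z=U'(r)$, the limit is zero by \eqref{eq:Neu}. If $z\perp\ell(r)$, it is zero because $|\Pi(t,r)z|\le C_rt^\beta$, $\beta>\frac12$ and $\zeta_n\in L^2(0,t_0)$. Together with the second equation in \eqref{eq:lin}, this gives, for $t<t_0$ and $i<n$,
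\begin{gather}
|\zeta_n(t)|\le C\sum_{l<n}\int_0^t|\p_l\zeta_l|\,dr,\label{eq:zn}\\
\zeta_i(t)=\Pi(t,t_0)\zeta_i(t_0)-\int_t^{t_0}\Pi(t,r)\,\p_i\zeta_n(r)\,dr.\label{eq:zi}
\end{gather}
The same holds for all tangential derivatives of $\zeta$.

In the rest of this step, constants may depend on the $L^2(0,t_0)$ norms of finitely many tangential derivatives of $\zeta(x',\cdot)$. By \eqref{eq:lin} these norms control the values at $t_0$. By \eqref{eq:zn}, $\zeta_n$ and its tangential derivatives are bounded. Suppose they are $O(t^a)$ for some $a\ge0$. Then \eqref{eq:zi} and \eqref{eq:Pi} show that $\zeta_i$ and its tangential derivatives are $O(t^{\min\{a,\ka-1\}})$. Now \eqref{eq:zn} improves $a$ to $\min\{a+1,\ka\}$. After finitely many steps,
\begin{equation}\label{eq:vert}
|\D_{x'}^k\zeta_n|\le Ct^\ka,\qquad |\D_{x'}^k\zeta_i|\le Ct^{\ka-1}\qquad(k\le2,\ i<n).
\end{equation}
Inserting the first estimate of \eqref{eq:Pi} into \eqref{eq:zi}, we obtain
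\begin{equation}\label{eq:exp}
|\zeta_i(x',t)-b_i(x')U'(t)|\le Ct^\beta,\qquad b_i:=\ell(t_0)\cdot\zeta_i(t_0)-\int_0^{t_0}\ell(r)\cdot\p_i\zeta_n(r)\,dr,
\end{equation}
and $|b_i|+|\D_{x'}b_i|\le C$.

\medskip\noindent\emph{Step 3 (Tangential derivatives).} Fix $i<n$. From \eqref{eq:lin} we compute
$$
\sum_{j=1}^n\p_j(\zeta_i\cdot\p_i\zeta_j)=|\p_i\zeta|^2 .
$$
By \eqref{eq:vert}, $\zeta_i\cdot\p_i\zeta_n\to0$ as $x_n\to0$. Hence
$$
\int_Q\eta^2|\p_i\zeta|^2\le4\int_Q|\D\eta|^2|\zeta_i|^2\qquad\text{for all }\eta\in C_c^\infty\big(B'_{1/2}\times(-\tfrac12,\tfrac12)\big).
$$
We iterate this inequality and use the Sobolev embedding in $x'$. It follows that the constants in Step 2 are universal for $x'\in B'_{1/4}$. Now \eqref{eq:lindecay} follows from \eqref{eq:vert} and \eqref{eq:exp}, with $b=(b_1(0),\dots,b_{n-1}(0),0)$. The estimate persists when the mollification is removed.
\end{proof}

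\section{Improvement of Flatness\\ (Proof of Theorems \ref{thm:flat} and \ref{thm:near})}\label{sec:flat}

Let $C_0:=2\max\{|\xi|:\tau(\xi)\le1\}$. We say that $\uu$ is \emph{$(\e,a)$-calibrated} in $B_r(x_0)$ in the direction $\nu$ if $x_0\in\Gamma(\uu)$, $\uu(x_0+\frac r2\nu)\neq0$, and
$$
\sup_{B_r(x_0)}|\uu|\le C_0r^\ka,\qquad \cE(\uu,x_0,r,\nu)\le\e,\qquad h\big(\uu(x_0+\tfrac r2\nu)\big)\le a .
$$
The last condition will keep the solution in the region where $P$ vanishes.

\begin{lem}[Improvement of Flatness]\label{lem:imp}
Let $\si'<\si$. There are a universal $\theta\in(0,\frac18)$ and $\e_0>0$, the latter depending also on $\si'$, such that the following holds. Let $\uu$ be a stationary solution which is $(\e,a)$-calibrated in $B_1$ in the direction $e_n$, with $0<\e\le\e_0$ and $a\le\si'$. Then $\uu$ is $(\theta^{2\al}\e,\ a+\e^{1/4})$-calibrated in $B_\theta$ in some direction $\nu$ with $|\nu-e_n|\le2C_*\sqrt\e$.
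\end{lem}

\begin{proof}
The constant $\theta$ is chosen in Step 4. Suppose that the conclusion fails for solutions $\uu_k$ which are $(\e_k,a_k)$-calibrated, with $\e_k\to0$ and $a_k\le\si'$. Let $N_k,Z^k,\cX_k$ be the associated quantities, so that $\int_{B_1}\cX_k\le\e_k$. We pass to subsequences without further mention.

\medskip\noindent\emph{Step 1 (Compactness).} By Lemma \ref{lem:profile}, $\uu_k\to U(x_n)$ locally uniformly for a profile $U$. Moreover $\uu_k=0$ on compact subsets of $\{x_n<0\}$ for large $k$. We have $h(U(\frac12))\le\si'$. By \eqref{eq:hmon}, $h(U)<\si$ on $(0,t_1)$ for some $t_1\in(\frac12,\frac34)$. Let $D:=B'_{1/2}\times(0,t_1)$.

By (C4), on each compact subset of $D$ and for large $k$, we have $P(\uu_k)=0$ and $Z^k$ solves \eqref{eq:lin} with $A=D^2\phi(\uu_k)$. In particular $|\dv Z^k|+|\operatorname{curl}Z^k|$ is locally bounded by a multiple of $|Z^k|$. By the Calder\'on--Zygmund estimates, $Z^k/\sqrt{\e_k}$ is bounded in $W^{1,q}_{\loc}(D)$ for every $q<\infty$. Thus
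\begin{equation}\label{eq:conv}
Z^k/\sqrt{\e_k}\to\zeta\quad\text{weakly in }L^2(B_1)\text{ and locally uniformly in }D,
\end{equation}
with $\zeta=0$ in $\{x_n<0\}$ and $\|\zeta\|_{L^2(B_1)}\le\sqrt2$.

\medskip\noindent\emph{Step 2 (Linearized problem).} The limit $\zeta$ solves \eqref{eq:lin} in $D$ with $A=D^2\phi(U(x_n))$. Take $X=\psi e_n$ in \eqref{eq:inner}. By \eqref{eq:T},
$$
\int N_k\cdot Z^k_j\ \p_j\psi=O(\e_k).
$$
Dividing by $\sqrt{\e_k}$ gives \eqref{eq:Neu}. So Proposition \ref{prop:lin} provides $b$ satisfying \eqref{eq:lindecay}. In particular $|\zeta|\le Cx_n^{\ka-1}$ in $B'_{1/4}\times(0,\frac14)$.

Let $y_k:=\tau(\uu_k)-x_n-c_k$, where $c_k\to0$ is chosen so that $y_k(\frac18e_n)=0$. By (C1),
\begin{equation}\label{eq:y}
\p_jy_k=\D\tau(\uu_k)\cdot Z^k_j\quad\text{in }\{\uu_k\ne0\}.
\end{equation}
Hence $y_k/\sqrt{\e_k}\to\varphi$ locally uniformly in $D$, with $\p_j\varphi=\D\tau(U)\cdot\zeta_j$. It follows that $|\D\varphi|+|\varphi|\le C$ in $B'_{1/4}\times(0,\frac14)$.

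\medskip\noindent\emph{Step 3 (No concentration on the free boundary).} We claim that for small $\de>0$
\begin{equation}\label{eq:noconc}
\limsup_{k\to\infty}\frac1{\e_k}\int_{B'_{1/8}\times(-\de,\de)}\cX_k\le C\big(\de^{2\ka-2}+\de^{1/2}\big).
\end{equation}
Let $S_\de:=B'_{1/5}\times(-2\de,2\de)$. For large $k$ we have $\tau(\uu_k)\le3\de$ and $|y_k|\le6\de$ in $S_\de$, and $\uu_k=0$ in $S_\de\cap\{x_n\le-\de\}$.

We first bound the height $y_k$. The functions $\phi$, $\phi\tau$ and $\phi\tau^2$ are $C^1$ on $\R^m$. So $\phi(\uu_k)y_k^2$ is Lipschitz, and by \eqref{eq:y}
$$
\p_n\big(\phi(\uu_k)y_k^2\big)=|N_k|^2y_k^2+y_k^2\,N_k\cdot Z_n^k+2y_k\,(\phi\D\tau)(\uu_k)\cdot Z_n^k\quad\text{a.e.}
$$
By homogeneity $\phi|\D\tau|\le C\tau|\D\phi|$. Hence the last two terms are bounded in $S_\de$ by $C\de|y_k||N_k||Z^k|$. Integrating over $S_\de$ and using Young's inequality, we get
$$
\int_{S_\de}|N_k|^2y_k^2\le2\int_{B'_{1/5}\times\{2\de\}}\phi(\uu_k)y_k^2+C\de^2\e_k .
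$$
Since $\phi(U(2\de))\le C\de^{2\ka-1}$ and $\varphi$ is bounded,
\begin{equation}\label{eq:height}
\limsup_{k\to\infty}\frac1{\e_k}\int_{S_\de}|N_k|^2y_k^2\le C\de .
\end{equation}

Now we apply \eqref{eq:cacc} with $c=c_k$ and a cutoff $\psi\in C_c^\infty(S_\de)$. We choose $\psi=1$ on $B'_{1/8}\times(-\de,\de)$, with $|\D\psi|\le C$ for $|x_n|\le\de$ and $|\D\psi|\le C/\de$ everywhere. We divide by $\e_k$, let $k\to\infty$, and estimate the right-hand side in three regions.
\begin{itemize}
\item The region $\{x_n\le-\de\}$ does not contribute.
\item The region $\{|x_n|<\de\}$ contributes at most $C(\de^{1/2}+\de)$, by \eqref{eq:height} and the Cauchy--Schwarz inequality.
\item In $\{x_n\ge\de\}$ the convergence is uniform, and the contribution is at most
$$
\frac C\de\int_{B'_{1/5}\times(\de,2\de)}\big(|\varphi|\,|U'|\,|\zeta|+\de|\zeta|^2\big)\le C\de^{2\ka-2}.
$$
\end{itemize}
This proves \eqref{eq:noconc}. As $\ka>1$, \eqref{eq:conv} and \eqref{eq:noconc} imply
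\begin{equation}\label{eq:strong}
Z^k/\sqrt{\e_k}\to\zeta\ \text{ strongly in }L^2(B_{1/8}),\qquad P(\uu_k)/\e_k\to0\ \text{ in }L^1(B_{1/8}).
\end{equation}

\medskip\noindent\emph{Step 4 (Improvement of flatness).} Let
$$
\nu_k:=\frac{e_n+\sqrt{\e_k}\,b}{|e_n+\sqrt{\e_k}\,b|}=e_n+\sqrt{\e_k}\,b+O(\e_k).
$$
We have $\D\uu_k-N_k\otimes\nu_k=Z^k-N_k\otimes(\nu_k-e_n)$. By \eqref{eq:strong} and \eqref{eq:lindecay},
$$
\lim_{k\to\infty}\frac{\cE(\uu_k,0,\theta,\nu_k)}{\e_k}=\frac1{2\theta^{n+s}}\int_{B_\theta}|\zeta-U'\otimes b|^2\le C\theta^{2\al_0}\le\frac12\theta^{2\al},
$$
where the last inequality fixes the universal constant $\theta$. By uniform convergence, $\sup_{B_\theta}|\uu_k|\le C_0\theta^\ka$ and $\uu_k(\frac\theta2\nu_k)\neq0$ for large $k$.

Finally, join $\frac12e_n$ to $\frac\theta2\nu_k$ by a downward vertical segment followed by a horizontal one. These paths stay in a compact subset of $D$. On them
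$$
\p_j\big(h(\uu_k)\big)=\D h\cdot Z_j^k+\de_{jn}\D h\cdot N_k ,
$$
and the last term is nonnegative by \eqref{eq:hmon}. So \eqref{eq:conv} gives
$$
h\big(\uu_k(\tfrac\theta2\nu_k)\big)\le a_k+O(\sqrt{\e_k})\le a_k+\e_k^{1/4}.
$$
Thus $\uu_k$ satisfies the conclusion for large $k$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:flat} and \ref{thm:near}]
By Proposition \ref{prop:cal}, in both cases $f$ ranges over a compact set of admissible directions. Fix $\si_1<\si'<\si$ such that $h<\si_1$ on this set. Let $\e_1>0$ be small, to be chosen.

\medskip\noindent\emph{Step 1.} We claim that, if $\bar\e$ is small depending on $\e_1$, then \eqref{eq:flat} implies the following.
\begin{enumerate}[(i)]
\item In $B_{3/4}$, $\uu=0$ for $x_n<-\e_1$ and $\uu\ne0$ for $x_n>\e_1$.
\item For every $x_0\in\Gamma(\uu)\cap B_{3/4}$, $\uu$ is $(\e_1,\si_1)$-calibrated in $B_{1/8}(x_0)$ in the direction $e_n$.
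\end{enumerate}
Indeed, let $\uu_k\to U_f(x_n)$ in $L^2(B_1)$. By Lemma \ref{lem:comp} the convergence is locally uniform, and (i) holds for large $k$. Both $\uu_k$ and $U_f(x_n)$ satisfy \eqref{eq:sub}. Hence $\int\eta|\D\uu_k|^2\to\int\eta|U_f'|^2$ for all test functions $\eta$, and the convergence is strong in $W^{1,2}_{\loc}$. Points of $\Gamma(\uu_k)\cap B_{3/4}$ accumulate only on $\{x_n=0\}$, and $U_f(x_n)$ has zero excess. This gives (ii) for large $k$, and the claim follows by contradiction.

\medskip\noindent\emph{Step 2.} Take $\e_1\le\e_0$ so small that $\si_1+\sum_{j\ge0}(\theta^{2\al j}\e_1)^{1/4}\le\si'$. After rescaling and rotating, we can apply Lemma \ref{lem:imp} indefinitely at each $x_0\in\Gamma(\uu)\cap B_{3/4}$. The resulting directions converge geometrically to a unit vector $\nu(x_0)$. For all $r\le\frac18$ we obtain
\begin{equation}\label{eq:decay}
|\nu(x_0)-e_n|\le C\sqrt{\e_1},\qquad \sup_{B_r(x_0)}|\uu|\le Cr^\ka,\qquad \cE(\uu,x_0,r,\nu(x_0))\le C\e_1r^{2\al}.
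\end{equation}

By Lemma \ref{lem:nondeg} and \eqref{eq:bounds}, $\int_{B_r(x_0)}|\uu|^2\ge cr^{n+2\ka}$. With the supremum bound in \eqref{eq:decay}, this gives $\int_{B_r(x_0)}|N|^2\ge cr^{n+s}$. Let $x_1\in\Gamma(\uu)\cap B_{3/4}$ with $r:=|x_1-x_0|\le\frac1{16}$. Comparing the excess in $B_r(x_0)$ and in $B_{2r}(x_1)$, we find
\begin{equation}\label{eq:holder}
|\nu(x_1)-\nu(x_0)|\le C\sqrt{\e_1}\,|x_1-x_0|^\al .
\end{equation}

\medskip\noindent\emph{Step 3.} By Lemma \ref{lem:profile} and \eqref{eq:decay}, there is a universal modulus of continuity $\omega$ such that, in $B_{r/2}(x_0)$,
$$
\uu=0\ \text{ if }(x-x_0)\cdot\nu(x_0)<-r\,\omega(\e_1r^{2\al}),\qquad \uu\ne0\ \text{ if }(x-x_0)\cdot\nu(x_0)>r\,\omega(\e_1r^{2\al}).
$$
For small $\e_1$, it follows that in $B_{1/32}(x_0)$ the solution vanishes in the cone $\{(x-x_0)\cdot e_n<-\frac12|x-x_0|\}$ and has no zeros in the opposite cone. Together with (i), this shows that in $B'_{1/2}\times(-\frac12,\frac12)$ the set $\{\uu\ne0\}$ is the region above the graph of a Lipschitz function $\varrho$ with $|\varrho|\le\e_1$. Letting $r\to0$, we see that the graph has a tangent plane at each of its points $x_0$, with normal $\nu(x_0)$. By \eqref{eq:decay} and \eqref{eq:holder}, $\|\varrho\|_{C^{1,\al}}\le C\sqrt{\e_1}\le1$.
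\end{proof}

\section{Points of least density\\ (Proof of Theorem \ref{thm:allard})}\label{sec:density}

We begin with a sharp inequality on the sphere $\p B_1\subset\R^n$, whose tangential gradient we denote by $\D_\theta$. Let $\Lambda:=\ka(\ka+n-2)$. For $\vv\in W^{1,2}(\p B_1;\R^m)$ set
$$
a(\vv):=\int_{\p B_1}\big(\Lambda|\vv|^2-|\D_\theta\vv|^2\big),\qquad b(\vv):=\int_{\p B_1}W(\vv),\qquad J:=b-\tfrac12a,
$$
and
$$
\cK:=\{\vv\not\equiv0:\ p\,b(\vv)\le a(\vv)\}.
$$
If a $\ka$-homogeneous map $\uu\in W^{1,2}_{\loc}$, $\uu\not\equiv0$, satisfies
\begin{equation}\label{eq:subineq}
\tfrac12\Delta|\uu|^2\ge|\D\uu|^2+pW(\uu),
\end{equation}
then radial test functions show that its trace belongs to $\cK$. This applies to half-space solutions.

\begin{prop}\label{prop:least}
The sets $\{\vv\in\cK:b(\vv)\le t\}$ are compact in $L^2(\p B_1)$. The minimizers of $b$ on $\cK$ are exactly the traces of $U_f(x\cdot e)$, with $f\in\cM$ and $|e|=1$.
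\end{prop}

\begin{proof}
\emph{Step 1 (Existence).} For $\vv\in\cK$ we have $\|\D_\theta\vv\|_{L^2}^2\le\Lambda\|\vv\|_{L^2}^2$. So the maps $\vv/\|\vv\|_{L^2}$ form a precompact subset of $L^2$, and therefore
$$
c\|\vv\|_{L^2}^p\le b(\vv)\le C\|\vv\|_{L^2}^2 .
$$
As $p<2$, the norm is bounded below on $\cK$, and it is bounded above on sublevel sets of $b$. Compactness follows, and $b_*:=\min_\cK b>0$ is attained. Let $\vv$ be a minimizer.

If $a(\mathbf w)>0$, then $t\mathbf w\in\cK$ for $t^{2-p}=p\,b(\mathbf w)/a(\mathbf w)$. The inequality $b(t\mathbf w)\ge b_*$ then gives
$$
a(\mathbf w)\le pb_*\big(b(\mathbf w)/b_*\big)^{2/p},
$$
which also holds trivially if $a(\mathbf w)\le0$. Equality holds for $\mathbf w=\vv$. The function $t\mapsto t-\frac p2b_*(t/b_*)^{2/p}$ has a critical point at $b_*$. Hence
\begin{equation}\label{eq:Jmin}
J(\mathbf w)\ge J(\vv)-C\big(b(\mathbf w)-b_*\big)^2\qquad\text{whenever }|b(\mathbf w)-b_*|\le b_*/2 .
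\end{equation}
In particular, the first variation of $J$ at $\vv$ vanishes along $(1+t\psi)\vv$ for smooth $\psi$, and along flows of smooth tangent fields.

\medskip\noindent\emph{Step 2 (Stationarity).} We claim that $\uu(x):=|x|^\ka\vv(x/|x|)$ satisfies \eqref{eq:sub} and \eqref{eq:inner} in $\R^n$. These identities express the vanishing of the first variation of $E$ along $\psi\uu$ and $X\cdot\D\uu$. In polar coordinates, with $X=X^T+X^r\theta$,
$$
\Delta\uu=r^{\ka-2}(\Delta_\theta\vv+\Lambda\vv),\qquad X\cdot\D\uu=r^{\ka-1}\big(X^T\cdot\D_\theta\vv+\ka X^r\vv\big).
$$
Thus, for test functions supported away from the origin, each of these first variations is an integral in $r$ of first variations of $J$ of the two types above. For the Dirichlet terms this is an integration by parts when $\vv$ is smooth, and it extends to $W^{1,2}$ by density. For the potential terms it uses only that $W(\uu)$ is homogeneous of degree $s=\ka p$. The origin is removable by a cutoff argument, since $n+s>1$. This proves the claim, so \eqref{eq:Weiss} and \eqref{eq:Poh} hold for $\uu$.

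\medskip\noindent\emph{Step 3 (Translations).} For $|z|<1$ let $\vv_z:=\uu(z+\cdot)|_{\p B_1}$ and $\p_z\uu:=z\cdot\D\uu$. The radial projection of $\p B_1(z)$ onto $\p B_1$ is a diffeomorphism depending smoothly on $z$. Hence $z\mapsto b(\vv_z)$ is smooth. For the same reason the integrals in \eqref{eq:Poh}, centered at $z$, are continuous in $r$ near $r=1$, so \eqref{eq:Poh} holds at $r=1$. Adding $\ka$ times the first identity to the second, we get
$$
(n+s)\int_{B_1(z)}\cL=\int_{\p B_1(z)}\big(\cL-|\uu_\rho|^2+\ka\,\uu\cdot\uu_\rho\big).
$$
By homogeneity, $r\uu_\rho-\ka\uu=-\p_z\uu$ on $\p B_r(z)$. Completing the square gives
$$
J(\vv_z)=(n+s)\,\Phi_\ka(z,1)+\frac12\int_{\p B_1(z)}|\p_z\uu|^2 .
$$
Moreover $\Phi_\ka(z,r)=\Phi_\ka(z/r,1)\to\Phi_\ka(0,1)$ as $r\to\infty$. So by \eqref{eq:Weiss}, as $z\to0$,
$$
\Phi_\ka(0,1)-\Phi_\ka(z,1)=\int_{\{|x-z|>1\}}\frac{|\p_z\uu|^2}{|x-z|^{n+2\ka}}\,dx=\frac12\int_{\p B_1}|\p_z\uu|^2+o(|z|^2).
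$$
Therefore
\begin{equation}\label{eq:trans}
J(\vv_z)=J(\vv)-\frac{n+s-1}2\int_{\p B_1}|\p_z\uu|^2+o(|z|^2).
\end{equation}
There is a hyperplane of vectors $z$ on which $b(\vv_z)-b_*=O(|z|^2)$. For these $z$, \eqref{eq:Jmin} and \eqref{eq:trans} force $\p_z\uu\equiv0$. Hence, for some unit vector $e$ and some $\xi_\pm\in\R^m$,
$$
\uu=\big((x\cdot e)^+\big)^\ka\xi_++\big((x\cdot e)^-\big)^\ka\xi_- .
$$

\medskip\noindent\emph{Step 4 (Conclusion).} By \eqref{eq:sub}, $\ka(\ka-1)|\xi_\pm|^2=pW(\xi_\pm)$. So each nonzero $\xi_\pm$ has the form $c_ff$ with $f\in\Sp$. Now $b(\vv)$ is a fixed multiple of $W(\xi_+)+W(\xi_-)$, and $W(c_ff)$ is a fixed multiple of $W(f)^\ka$. We compare with the half-space solutions with direction in $\cM$, which belong to $\cK$ and all have the same value of $b$. It follows that exactly one of $\xi_\pm$ is nonzero, and that its direction lies in $\cM$.
\end{proof}

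\begin{proof}[Proof of Theorem \ref{thm:allard}]
Let $x_0=0$, and write $\uu_r:=\uu_{0,r}$ and $\Phi(r):=\Phi_\ka(0,r)$. By assumption $\Phi$ is bounded on some interval $(0,r_0]$. Set
$$
H(r):=\int_{\p B_1}|\uu_r|^2,\qquad V(r):=\int_{B_1}W(\uu_r).
$$
The first identity in \eqref{eq:Poh} gives
\begin{equation}\label{eq:HV}
\Phi(r)=\tfrac14\,rH'(r)+\tfrac1\ka V(r).
\end{equation}
From \eqref{eq:Weiss} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:Hosc}
\big|H(r)^{1/2}-H(r')^{1/2}\big|^2\le|\log(r/r')|\ |\Phi(r)-\Phi(r')| .
\end{equation}

\medskip\noindent\emph{Step 1 (Growth).} We claim that $\liminf_{r\to0}H(r)<\infty$. Suppose not. Then by \eqref{eq:Hosc}, for small $r$, $H$ is comparable to $H(r)$ on $[r/2,r]$. So $\int_{B_{3/4}}|\uu_r|^2\ge cH(r)$, while $\sup_{B_{3/4}}|\uu_r|^2\le CH(r)$ by subharmonicity. Hence $V\ge cH^{p/2}$. By \eqref{eq:HV}, $-rH'\ge cH^{p/2}$ for small $r$, which integrates to $H(r)\ge c|\log r|^\ka$. But \eqref{eq:Hosc} gives $H(r)\le C|\log r|$. Since $\ka>1$, this is a contradiction.

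\medskip\noindent\emph{Step 2 (Blow-up).} Choose $r_k\to0$ with $H(r_k)$ bounded. By \eqref{eq:Hosc} and subharmonicity, $\uu_{r_k}$ is bounded in $L^2_{\loc}(\R^n)$. By \eqref{eq:bounds}, a subsequence converges boundedly in $L^2_{\loc}$, and weakly in $W^{1,2}_{\loc}$, to a map $\uu_0$. This map is $\ka$-homogeneous by \eqref{eq:Weiss}. It is not identically zero, by Lemma \ref{lem:nondeg} and \eqref{eq:bounds}. It satisfies \eqref{eq:subineq} by lower semicontinuity. So its trace $\vv$ lies in $\cK$.

We integrate \eqref{eq:HV} against $dr/r$ over $(r_k/2,r_k)$. Since $H(r_k)-H(r_k/2)\to0$ by \eqref{eq:Hosc}, we obtain
$$
\Theta(0)=\frac1\ka\int_{B_1}W(\uu_0)=\frac{b(\vv)}{\ka(n+s)} .
$$
The same formula, applied to $U_f(x_n)$ with $f\in\cM$, gives $\Theta_0=b_*/(\ka(n+s))$. Hence $\Theta(0)\ge\Theta_0$.

\medskip\noindent\emph{Step 3 (Regularity).} By Proposition \ref{prop:least}, there is a universal $\e_*>0$ such that $\Theta(0)<\Theta_0+\e_*$ implies
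$$
\|\uu_0-U_f(x\cdot e)\|_{L^2(B_1)}\le\bar\e/2
$$
for some $f\in\cM$ and some unit vector $e$. After a rotation, $\uu_{r_k}$ then satisfies \eqref{eq:flat} for large $k$, and Theorem \ref{thm:flat} concludes the proof.
\end{proof}

\end{document}
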